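\documentclass[10pt]{article}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem*{quec}{Conjecture (holomorphic QUE for $\mathcal{A}_n$)}
\newtheorem*{theorem1}{Theorem 1}
\newtheorem*{theorem2}{Theorem 2}
\newtheorem*{lemma1.3}{Lemma 1.3}
\newtheorem*{lemma2.2}{Lemma 2.2}
\newtheorem*{theorem2.3}{Theorem 2.3}
\newtheorem*{lemma3a}{Lemma 3a}
\newtheorem*{lemma3b}{Lemma 3b}
\newtheorem*{lemma3c}{Lemma 3c}
\newtheorem*{lemma3d}{Lemma 3d}
\newtheorem*{lemma4.1}{Lemma 4.1}
\newtheorem*{lemma4.2}{Lemma 4.2}
\newtheorem*{lemma5.1}{Lemma 5.1}
\newtheorem*{lemma5.2}{Lemma 5.2}
\newtheorem*{lemmaA.1}{Lemma A.1}
\newtheorem*{lemmaA.2}{Lemma A.2}
\newtheorem*{corollaryB.1}{Corollary B.1}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\M}{\mathcal{M}}
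\newcommand{\Sp}{{\rm Sp}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Shifted Convolution Sums and the Quantum Limits\\ of the Maass Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, unconditionally and in every even degree $n$, all weak limits of the mass measures of forms in the Maass space, the linear span of the Ikeda lifts, as the weight tends to infinity. For $n\geqslant 4$ the only limit is the uniform measure: every form in the space equidistributes, whether or not it is a Hecke eigenform. For $n=2$ the limits are exactly the convex combinations of the uniform measure and of countably many scars on totally geodesic hyperbolic $3$-folds. Hecke eigenforms do not scar. The proof obtains cancellation in shifted convolution sums of Fourier--Jacobi coefficients from involutions attached to the small prime factors of the index.
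\end{abstract}

\section{Introduction}
This paper concerns the \textit{shifted convolution sums}
\begin{equation}
\sum_{T} a(T)\overline{a(T+S)}, \label{SCS}
\end{equation}
where the $a(T)$ are the Fourier coefficients of a Siegel cusp form of degree $n$ and weight $k$, suitably weighted, $S\neq 0$ is fixed, and the entries of $T$ have size about $k$. These sums govern Quantum Unique Ergodicity (QUE) on Siegel modular varieties.

In degree one, Holowinsky [Ho] bounded such sums by separating the small prime factors of $t$ from those of $t+\ell$ and using multiplicativity. For $n\geqslant 2$ the coefficients are not multiplicative. We show that the small prime factors can still be used when $a(T)$ depends only on the genus of $T$. Group the terms of (\ref{SCS}) by the upper left entry $t$ of $T$. Each odd prime $p\,\|\,t$ gives an involution fixing the $t$-th Fourier--Jacobi coefficient. The involutions belonging to $t$ are incompatible with those belonging to $t+\ell$, and this forces cancellation.

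Invariance under an involution is a linear condition, so the method is not confined to eigenforms. Let $\M_k$ be the \textit{Maass space}, spanned by the Ikeda lifts of even degree $n$ and even weight $k$. Its dimension is $k/6+O(1)$. Write $\mu_F$ for the normalized mass of $F$ on $\mathcal{A}_n=\Sp_{2n}(\Z)\backslash\HH_n$, and $\mu_0$ for the uniform probability measure. A \textit{quantum limit} is a weak limit of measures $\mu_F$ with $F\in\M_k$ and $k\to\infty$.

\begin{theorem1}
Let $n\geqslant 4$ be even. For every bounded continuous function $\psi$ on $\mathcal{A}_n$,
\begin{equation*}
\sup_{0\neq F\in\M_k}\big|\mu_F(\psi)-\mu_0(\psi)\big|\longrightarrow 0\qquad\text{as } k\longrightarrow\infty .
\end{equation*}
\end{theorem1}

This fails in degree two, and we can say exactly how. For each positive $D\equiv 0,3 \pmod 4$ there is a natural probability measure $\nu_D$ on a union of totally geodesic hyperbolic $3$-folds in $\mathcal{A}_2$, and a normalized Poincar\'e series $G_{k,D}\in\M_k$ (see \S1.3).

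\begin{theorem2}
Let $n=2$. The quantum limits are precisely the measures
\begin{equation}
\sum_D\alpha_D\nu_D+\Big(1-\sum_D\alpha_D\Big)\mu_0,\qquad \alpha_D\geqslant 0,\quad \sum_D\alpha_D\leqslant 1. \label{limits}
\end{equation}
A sequence of unit vectors $F\in\M_k$ has the limit (\ref{limits}) if and only if $|\langle F,G_{k,D}\rangle|^2\to\alpha_D$ for every $D$. For Hecke eigenforms all $\alpha_D$ vanish.
\end{theorem2}

\begin{remark}
Theorem 1 says that multiplication by $\psi$, compressed to $\M_k$, tends to a scalar in operator norm. In particular $\sum_{G\neq F}|\langle\psi F,G\rangle|^2\to 0$ when $F$ and $G$ belong to an orthonormal basis of $\M_k$. Theorem 2 shows that this is not a formal consequence of equidistribution for a basis of eigenforms.
\end{remark}
\begin{remark}
The zero divisors of all forms in $\M_k$ equidistribute when $n\geqslant 4$. In degree two they do so whenever $\sum\alpha_D<1$ (Appendix B).
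\end{remark}
\begin{remark}
We prove no rate of convergence. The method also says nothing about Siegel eigenforms outside $\M_k$, for which the conjecture in \S1.2 remains open.
\end{remark}

\subsection{Siegel modular forms}
Let $\HH_n$ be the space of complex symmetric matrices $Z=X+iY$ with $Y>0$, and put $d\mu=(\det Y)^{-n-1}dXdY$ and $\Gamma_n=\Sp_{2n}(\Z)$. A cusp form of weight $k$ has an expansion $F(Z)=\sum a(T)e(\tr TZ)$ over positive definite half-integral $T$. We set
\begin{equation*}
\langle F,G\rangle=\int_{\mathcal{A}_n}F\overline{G}(\det Y)^k d\mu,\qquad d\mu_F=\|F\|^{-2}|F|^2(\det Y)^k d\mu .
\end{equation*}
We write $T[u]={}^tuTu$. The degree $n$ is fixed and even, $k$ is large and even, and implied constants may depend on $n$.

Let $f$ be a normalized Hecke eigenform in $S_{2k-n}(\SL_2(\Z))$. Ikeda [Ik] attaches to $f$ a cuspidal Hecke eigenform of degree $n$ and weight $k$ with standard $L$-function
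\begin{equation}
\zeta(s)\prod_{j=1}^n L(s+k-j,f). \label{standard}
\end{equation}
For $n=2$ this is the Saito--Kurokawa lift. Ikeda's formula expresses $a(T)$ through $\det T$ and the local Siegel series of $T$. Hence every $F\in\M_k$ satisfies
\begin{equation}
a(T)=a(T')\quad\text{if $T$ and $T'$ are $\GL_n(\Z_p)$-equivalent for all $p$.}\label{genus}
\end{equation}
For $n=2$ one has more precisely [E-Z, \S6]
\begin{equation}
a\begin{pmatrix}t&r/2\\ r/2&m\end{pmatrix}=\sum_{d\mid(t,r,m)}d^{k-1}c\Big(\frac{4tm-r^2}{d^2}\Big),\label{maass}
\end{equation}
where the $c(D)$ are the coefficients of an arbitrary Jacobi cusp form of weight $k$ and index one.

\subsection{Quantum Unique Ergodicity}
On the modular surface, the conjecture of Rudnick and Sarnak [R-S] was proved for Hecke--Maass forms by Lindenstrauss [Li] and Soundararajan [So]. The effective version sought in [Ho] was recently obtained by Huang, Thorner and Zenz independently (see [Hu], [Ze]). The holomorphic case is due to Holowinsky and Soundararajan [H-S]. Its extension to higher rank was formulated by Cogdell and Luo [C-L].
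\begin{quec}
If $F$ runs through cuspidal Hecke eigenforms for $\Gamma_n$ of weight $k\to\infty$, then $\mu_F\to\mu_0$.
\end{quec}

The closest earlier work is by J\"a\"asaari, Lester and Saha [J-L-S]. They prove the conjecture for Saito--Kurokawa lifts under the Generalized Riemann Hypothesis, by taking absolute values in (\ref{SCS}) and estimating moments of central $L$-values. For Ikeda lifts, Liu [Liu] and, conditionally, Katsurada and Kim [K-Ki] treated test functions which are degenerate Eisenstein series. De Faveri and Shem-Tov [dF-S] study lifts on hyperbolic $4$-manifolds.

Theorems 1 and 2 contain the conjecture for Ikeda lifts, with no unproved hypothesis. Their main point, however, is that they concern arbitrary vectors in spaces of unbounded dimension. The conjecture of [R-S] is likewise a statement about all eigenfunctions, rather than about a Hecke basis.

The deepest results we quote are Deligne's bound, the formula of Katsurada and Kawamura [K-K] for the norms of Fourier--Jacobi coefficients, and the equidistribution theorem of Einsiedler, Margulis, Mohammadi and Venkatesh [E-M-M-V].

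\subsection{The obstacle in degree two}
Let $n=2$. For $\mathbf{x}=(a,T,b)$ with $a,b\in\Z$ and $T$ half-integral, put
\begin{equation*}
\mathbf{x}(Z)=a\det Z+\tr(TZ)+b,\qquad D(\mathbf{x})=4(\det T-ab).
\end{equation*}
The group $\Gamma_2$ acts on these vectors and preserves the form $D(\cdot)$, which has signature $(2,3)$. If $D(\mathbf{x})=D>0$ then, with a suitable scaling of the invariant metric,
\begin{equation}
|\mathbf{x}(Z)|^2=D\det Y\,\cosh^2{\rm dist}(Z,C_{\mathbf{x}}),\label{cosh}
\end{equation}
where $C_{\mathbf{x}}\subset\HH_2$ is a totally geodesic hyperbolic $3$-space. Let $\nu_D$ be the normalized volume on the image in $\mathcal{A}_2$ of the $C_{\mathbf{x}}$ with $\mathbf{x}$ primitive and $D(\mathbf{x})=D$. Let $G_{k,D}$ be the sum of $\mathbf{x}(Z)^{-k}$ over the same $\mathbf{x}$, divided by its norm. Relative Poincar\'e series of this kind concentrate on Lagrangian submanifolds; compare [B-P-U].

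Such concentration is visible in the first few coefficients $c(D)$. For $\|F\|=1$ set
\begin{equation*}
\rho_F(D)=\frac{\Gamma(k)\Gamma(k-3/2)}{(4\pi)^k(\pi D)^{k-3/2}}\,|c(D)|^2 .
\end{equation*}
Call a sequence of unit vectors $F\in\M_k$ with $k\to\infty$ \textit{admissible} if either $n\geqslant 4$, or $n=2$ and $\rho_F(D)\to0$ for every fixed $D$.

\begin{lemma1.3}
Along every admissible sequence, $\mu_F(\psi)\to\mu_0(\psi)$ for all bounded continuous $\psi$.
\end{lemma1.3}

Theorem 1 is the case $n\geqslant4$. Theorem 2 is deduced from the case $n=2$ in Appendix A.

\section{Proof of Theorem 1, the involution method}
We first express the mass of $F$ through shifted sums of Fourier--Jacobi coefficients. We then use the primes dividing $t$ to remove the shift. The remaining sums are estimated in \S3, by means of the primes dividing $t+\ell$. Throughout, $F\in\M_k$ has norm one and $g=n-1$.

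\subsection{Fourier--Jacobi coefficients}
Write
\begin{equation*}
Z=\begin{pmatrix}x+iy+\lambda\cdot z&{}^tz\\ z&\tau\end{pmatrix},\qquad z=\tau\lambda+\kappa,
\end{equation*}
with $x\in\R$, $y>0$, $\lambda,\kappa\in\R^g$ and $\tau\in\HH_g$. Put $V={\rm Im}\,\tau$, and regard $v=(\lambda,\kappa)$ as a row vector. Then $\det Y=y\det V$ and $d\mu=dx\,dv\,d\tau\,y^{-n-1}dy$, where $d\tau$ is the invariant measure on $\HH_g$.

Let $[v,v']=\lambda\cdot\kappa'-\lambda'\cdot\kappa$. The Heisenberg subgroup of $\Sp_{2n}(\R)$ fixes $\tau$ and $y$, and acts by $(v,x)\mapsto(v+w,\,x+s+[w,v])$. For $t\in\Z$ and $w\in\R^{2g}$ we accordingly define
\begin{equation}
L^t_wf(v)=e(t[w,v])f(v+w),\qquad\text{so that}\quad L^t_wL^t_{w'}=e(t[w',w])L^t_{w+w'} .\label{L}
\end{equation}
Let $\mathcal{H}_t$ be the Hilbert space of functions fixed by all $L_w^t$ with $w\in\Z^{2g}$, with the norm of $L^2([0,1]^{2g})$. The Fourier--Jacobi expansion reads
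\begin{equation}
F(Z)(\det Y)^{k/2}=\sum_{t\geqslant1}y^{k/2}e^{-2\pi ty}f_t(\tau;v)e(tx),\qquad f_t(\tau)\in\mathcal{H}_t .\label{FJ}
\end{equation}
For $\gamma\in\Gamma_g$, modularity gives
\begin{equation}
f_t(\gamma\tau;v)=\epsilon(\gamma,\tau)f_t(\tau;v\gamma),\qquad|\epsilon(\gamma,\tau)|=1.\label{equiv}
\end{equation}
Thus $L^t_w$ at the point $\gamma\tau$ corresponds to $L^t_{w\gamma}$ at the point $\tau$.

For $T=\left(\begin{smallmatrix}t&{}^tr/2\\ r/2&M\end{smallmatrix}\right)$, the matrix $Q=4tM-r\,{}^tr$ is integral and positive definite. Put $a(t,r,Q)=a(T)$, and put $a(t,r,Q)=0$ for triples which do not arise in this way. This number depends only on $r$ modulo $2t$, and
\begin{equation*}
f_t(\tau)=(\det V)^{k/2}\sum_{r\,(2t)}\sum_Qa(t,r,Q)\,e\Big(\frac{\tr Q\tau}{4t}\Big)\theta_r,\qquad
\theta_r=\sum_{s\equiv r\,(2t)}e\Big(t\tau\Big[\lambda+\frac{s}{2t}\Big]+(s+t\lambda)\cdot\kappa\Big).
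\end{equation*}
The $\theta_r$ are orthogonal, with $\|\theta_r\|^2=(4t)^{-g/2}(\det V)^{-1/2}$. A function $\phi(r)$ acts on their span by $\theta_r\mapsto\phi(r)\theta_r$. Integrating over ${\rm Re}\,\tau$ modulo one gives
\begin{equation}
P_t(V;\phi):=\int\langle\phi f_t,f_t\rangle\,d\,{\rm Re}\,\tau=\frac{(\det V)^{k-1/2}}{(4t)^{g/2}}\sum_{r\,(2t)}\sum_Q\phi(r)|a(t,r,Q)|^2e^{-\pi\tr(QV)/t}.\label{parseval}
\end{equation}

Let $A(t)=\int_{\mathcal{A}_g}\|f_t(\tau)\|^2d\tau$. By (\ref{equiv}), $\int_\Omega\|f_t\|^2d\tau\ll_\Omega A(t)$ for compact $\Omega\subset\HH_g$. Lemma 4.1 will show that
\begin{equation}
A(t)\ll B(t):=\frac{(4\pi)^k}{\Gamma(k)}t^{k-1}\sigma(t),\qquad\sigma(t)=\sum_{m\mid t}\frac{d_3(m)}{\sqrt m}.\label{AB}
\end{equation}
Expanding the square shows that $\sum_{t\leqslant x}\sigma(t)^2\ll x$. Inserting the factor $(y/y_0)^{n\mp1}\geqslant 1$ gives
\begin{equation}
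B(t)\int_{y_0}^\infty y^{k-n-1}e^{-4\pi ty}dy\ll y_0^{-n}\sigma(t)\min\Big(\frac{y_0}{k},\frac{k}{y_0t^2}\Big).\label{tail}
\end{equation}
Fix $R\geqslant2$ and put $I(t)=\int_{1/R}^Ry^{k-n-1}e^{-4\pi ty}dy$. By (\ref{tail}) and Cauchy's inequality, any fixed set $\mathcal{E}$ of upper density at most $\varepsilon$ satisfies
\begin{equation}
\sum_tB(t)I(t)\ll_R1,\qquad\limsup_{k\to\infty}\sum_{t\in\mathcal{E}}B(t)I(t)\ll_R\sqrt\varepsilon.\label{density}
\end{equation}
We may therefore discard those $t$ whose factorization is atypical. In particular, for fixed $J$ and $q_0$, the integers with fewer than $J$ primes $q\,\|\,t$ in $(q_0,z]$ have density tending to zero as $z\to\infty$, because $\sum 1/q$ diverges.

\subsection{The involutions attached to the prime factors}
Let $p$ be an odd prime with $p\,\|\,t$. By (\ref{L}), the operators $U_p(a)=L^t_{a/p}$ with $a\in\Z^{2g}$ are unitary on $\mathcal{H}_t$ and depend only on $a$ modulo $p$. They commute for different primes, and
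\begin{equation}
U_p(a)U_p(b)=e\big(t[b,a]/p^2\big)U_p(a+b).\label{U}
\end{equation}
Define
\begin{equation*}
W_p=p^{-g}\sum_{a\,(p)}U_p(a).
\end{equation*}
Since $p\nmid t/p$, relation (\ref{U}) gives
\begin{equation}
W_p^*=W_p,\qquad W_p^2=1,\qquad W_pU_p(a)W_p=U_p(-a).\label{W}
\end{equation}
On Jacobi forms these are the Atkin--Lehner type involutions of [E-Z, \S5]. We need them on the whole of $\mathcal{H}_t$.

\begin{lemma2.2}
We have $W_pf_t(\tau)=f_t(\tau)$.
\end{lemma2.2}
\begin{proof}
For $a,b\in\Z^g$, substitution in the definition of $\theta_r$ gives
\begin{equation}
U_p(a,b)\theta_r=e\big((r+ta/p)\cdot b/p\big)\,\theta_{r+2ta/p}.\label{Utheta}
\end{equation}
Summing over $a$ and $b$, we get $W_p\theta_r=\theta_{r^*}$, where $r^*\equiv-r\pmod p$ and $r^*\equiv r\pmod{2t/p}$. The quadratic form attached to $(t,r,Q)$ is
\begin{equation}
t\Big(u_0+\frac{r\cdot u}{2t}\Big)^2+\frac{Q[u]}{4t}.\label{square}
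\end{equation}
Replacing $r$ by $r^*$ amounts to the substitution $u_0\mapsto u_0+(r^*-r)\cdot u/2t$, which is integral away from $p$. It also amounts to $u_0\mapsto-u_0-(r^*+r)\cdot u/2t$, which is integral at $p$. Hence $a(t,r^*,Q)=a(t,r,Q)$ by (\ref{genus}).
\end{proof}

\subsection{Removing the shift}
Fix $\ell\neq0$. Let $\Psi(\tau,y;v)$ be smooth, lie in $\mathcal{H}_\ell$ as a function of $v$, and vanish unless $\tau$ lies in a compact set $\Omega$ and $1/R\leqslant y\leqslant R$. By (\ref{FJ}), the integral of $\Psi e(\ell x)$ against $|F|^2(\det Y)^kd\mu$, over $\HH_n$ modulo the integral Heisenberg group, is the shifted sum
\begin{equation*}
S_\ell(\Psi)=\sum_t\iint y^{k-n-1}e^{-2\pi(2t+\ell)y}\,\langle f_t,\overline\Psi f_{t+\ell}\rangle\,d\tau\,dy .
\end{equation*}
We claim that along an admissible sequence
\begin{equation}
S_\ell(\Psi)\longrightarrow0.\label{goal}
\end{equation}
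The input is the following estimate for sums with no shift, which is proved in \S3.

\begin{theorem2.3}
Fix $w,\xi\in\Q^{2g}$ with $\xi\neq0$, and a compact set $\Omega\subset\HH_g$. Along an admissible sequence,
\begin{equation*}
\sum_{t:\ \xi+2tw\in\Z^{2g}}I(t)\int_\Omega\big|\big\langle e([\xi,\cdot])L^t_wf_t,f_t\big\rangle\big|\,d\tau\longrightarrow0 .
\end{equation*}
\end{theorem2.3}

To prove (\ref{goal}) we may assume $\ell>0$, by complex conjugation. Let $J>2\ell$. Choose $z$ so large that the set $\mathcal{T}$ of integers with at least $J$ primes $p\,\|\,t$ in $(J,z]$ has density at least $1-J^{-2}$. For $t\in\mathcal{T}$, let $\mathcal{W}_t$ be the average of $W_p$ over the first $J$ such primes. This operator is self-adjoint and fixes $f_t$. Put $H_t=\overline\Psi f_{t+\ell}\in\mathcal{H}_t$. Cauchy's inequality and (\ref{density}) give, for large $k$,
\begin{equation}
|S_\ell(\Psi)|^2\ll_\Psi\frac1J+\sum_{t\in\mathcal{T}}\iint y^{k-n-1}e^{-4\pi(t+\ell)y}\|\mathcal{W}_tH_t\|^2d\tau\,dy.\label{CS}
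\end{equation}
This use of an average over prime divisors follows Daboussi and K\'atai [Ka].

Open the square. The terms with $p=p'$ give $J^{-1}\|H_t\|^2$. For $p\neq p'$, the operator $W_pW_{p'}$ is a combination of the $L_w^t$ with $w=a/p+a'/p'$, and the coefficients have modulus $(pp')^{-g}\leqslant 1/J$. Separating $w=0$, we find
\begin{equation}
\|\mathcal{W}_tH_t\|^2\leqslant\frac2J\|H_t\|^2+\sum_{w\in\Sigma,\ tw\in\Z^{2g}}|\langle L^t_wH_t,H_t\rangle|.\label{opened}
\end{equation}
Here $\Sigma$ is a finite set depending only on $J$ and $z$. Every $w\in\Sigma$ has $2\ell w\notin\Z^{2g}$, because $p,p'>2\ell$. Next,
\begin{equation*}
\langle L^t_wH_t,H_t\rangle=\langle\Psi_w\,L_w^{t+\ell}f_{t+\ell},f_{t+\ell}\rangle,\qquad\Psi_w(v)=e(-\ell[w,v])\Psi(v)\overline{\Psi(v+w)}.
\end{equation*}
As $\Psi\in\mathcal{H}_\ell$, we have $\Psi_w(v+m)=e(-2\ell[w,m])\Psi_w(v)$ for $m\in\Z^{2g}$. Therefore
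\begin{equation*}
\Psi_w=\sum_{\xi\in-2\ell w+\Z^{2g}}c_\xi(\tau,y)\,e([\xi,v]),\qquad\sum_\xi\sup|c_\xi|<\infty .
\end{equation*}
The frequency $\xi=0$ does not occur, and every $\xi$ which does occur has $\xi+2(t+\ell)w\in\Z^{2g}$. By Theorem 2.3 and dominated convergence, the last sum in (\ref{opened}) contributes $o(1)$ to (\ref{CS}). Hence $\limsup|S_\ell(\Psi)|^2\ll_\Psi1/J$. Letting $J\to\infty$ proves (\ref{goal}).

\subsection{Establishing Lemma 1.3 and concluding Theorem 1}
The numbers $1/y(\gamma Z)$, $\gamma\in\Gamma_n$, are the squared lengths of the primitive vectors in the covolume one lattice attached to $Z$. By Mahler's criterion, the set of $Z\in\mathcal{A}_n$ with $y(\gamma Z)\leqslant y_0$ for all $\gamma$ is compact. By unfolding and (\ref{tail}), its complement has $\mu_F$-measure
\begin{equation}
\ll\sum_tA(t)\int_{y_0}^\infty y^{k-n-1}e^{-4\pi ty}dy\ll y_0^{-n},\label{tight}
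\end{equation}
uniformly for $F\in\M_k$. So no mass escapes, and it suffices to identify each weak limit $\nu$ of an admissible sequence. We regard $\nu$ as a $\Gamma_n$-invariant measure on $\HH_n$.

Let $\psi\in C_c^\infty(\HH_n)$. Sum $\psi$ over the integral Heisenberg group and expand the result as $\sum_\ell\Psi_\ell\,e(\ell x)$. Each $\Psi_\ell$ is as in \S2.3, and $\sum\sup|\Psi_\ell|<\infty$. By (\ref{goal}), only $\Psi_0$ contributes to $\nu(\psi)$. Translating $\psi$ in $x$ does not change $\Psi_0$. Thus $\nu$ is invariant under $x\mapsto x+s$ for all real $s$.

These translations are the symplectic transvections along one primitive vector. The stabilizer of $\nu$ in $\Sp_{2n}(\R)$ is closed and contains $\Gamma_n$. It therefore contains the transvections along all primitive vectors, and hence along all vectors. These generate $\Sp_{2n}(\R)$, so $\nu=\mu_0$. This proves Lemma 1.3. Theorem 1 follows, since for $n\geqslant4$ every sequence of unit vectors is admissible.

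\section{Sums without a shift}
We now prove Theorem 2.3. Write $\xi=ch$ with $h\in\Z^{2g}$ primitive and $c\in\Q^\times$. All primes $q$ in this section are odd, and so large that $c$ is a unit and $w$ is integral at $q$. Let $N$ be a product of $J$ distinct primes $q\,\|\,t$. Given units $u_q$ modulo $q$, put
\begin{equation*}
C_q(a)=\tfrac12\big(U_q(a)+U_q(-a)\big),\qquad\mathcal{C}_h=\prod_{q\mid N}C_q(u_qh)^2 .
\end{equation*}

\begin{lemma3a}
Suppose that $\xi+2tw\in\Z^{2g}$, and let $\mathcal{X}=e([\xi,\cdot])L_w^t$. For suitable units $u_q$,
\begin{equation*}
|\langle\mathcal{X}f_t,f_t\rangle|^2\leqslant\|f_t\|^2\,\langle\mathcal{C}_hf_t,f_t\rangle .
\end{equation*}
\end{lemma3a}
\begin{proof}
By (\ref{L}) we have $L^t_u\mathcal{X}=e([\xi+2tw,u])\mathcal{X}L_u^t$. So $\mathcal{X}$ is unitary on $\mathcal{H}_t$. Note that $\xi+2tw\equiv ch\pmod q$, and choose $u_q$ with $2(t/q)u_q\equiv c\pmod q$. By (\ref{U}), the operators $\mathcal{X}$ and $U_q(u_qh)$ then have the same commutator with every $U_q(a)$. Hence $\mathcal{X}=\mathcal{X}'\prod_qU_q(u_qh)$, where $\mathcal{X}'$ is unitary and commutes with each $W_q$. Now average over conjugation by the $W_q$. By (\ref{W}) and Lemma 2.2,
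\begin{equation*}
\langle\mathcal{X}f_t,f_t\rangle=\Big\langle\mathcal{X}'\prod_{q\mid N}C_q(u_qh)f_t,f_t\Big\rangle .
\end{equation*}
Cauchy's inequality finishes the proof.
\end{proof}

For $h_0=(0,e_1)$, formula (\ref{Utheta}) shows that $\mathcal{C}_{h_0}$ acts on the $\theta_r$ by
\begin{equation}
\phi_0(r)=\prod_{q\mid N}\cos^2(2\pi u_qr_1/q).\label{cos}
\end{equation}
The mean of $\phi_0$ is $2^{-J}$. This is the saving exploited by Hooley [Hoo] for roots of congruences. It remains to show that $f_t$ is not concentrated on the few $r$ where $\phi_0$ is large.

We begin with $n\geqslant4$. By a \textit{genus} we mean a class of positive definite integral $g\times g$ matrices under simultaneous equivalence by $\SL_g(\Q)$ and by $\SL_g(\widehat\Z)$.

\begin{lemma3b}
Let $g\geqslant3$ and $\eta>0$. Let $\omega\geqslant0$ be smooth and compactly supported on $\SL_g(\R)$, and let $\phi\geqslant0$ be a function on symmetric matrices modulo $N$. There is a number $\Delta$ with the following property. Suppose that the primitive integral multiple of $Q_0$ has determinant greater than $\Delta$, and let $\mathcal{G}$ be the genus of $Q_0$. Then for every measurable $H\geqslant0$,
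\begin{equation*}
\sum_{Q\in\mathcal{G}}\phi(Q)\int\omega(x)H(Q[x])dx\leqslant(\overline\phi+\eta)\sum_{Q\in\mathcal{G}}\int\omega(x)H(Q[x])dx,
\end{equation*}
where $\overline\phi$ is the mean of $\phi(Q_0[u])$ over $u\in\SL_g(\widehat\Z)$.
\end{lemma3b}
\begin{proof}
Let $\mathbf{G}=\SL_g$ and $\mathbf{H}={\rm SO}(Q_0)$. Write $[\mathbf{G}]$ and $[\mathbf{H}]$ for the adelic quotients, with their probability measures. For fixed $\Phi\in C_c^\infty([\mathbf{G}])$ we have
\begin{equation}
\sup_{x\in\mathbf{G}(\R)}\Big|\int_{[\mathbf{H}]}\Phi(sx)ds-\int_{[\mathbf{G}]}\Phi\Big|\longrightarrow0\label{EMMV}
\end{equation}
as the determinant of the primitive multiple of $Q_0$ tends to infinity. Indeed, the measure on $[\mathbf{H}]x$ is an average of translates, by elements of $\mathbf{G}(\R)\mathbf{G}(\widehat\Z)$, of the measures on $[{\rm Spin}(Q)]$ with $Q\in\mathcal{G}$. By [E-M-M-V, Theorem 1.5], each of these integrates $\Phi$ correctly up to a negative power of its volume. Since ${\rm Spin}(Q)(\R)$ is compact, this volume is, up to a constant, at least that of the orbit in [E-M-M-V, Lemma 3.3]. It is therefore at least a power of the class number of the genus, which tends to infinity.

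Define $\tilde\phi$ on $\mathbf{G}(\R)\times\mathbf{G}(\widehat\Z)$ by $\tilde\phi(x,u)=\omega(x)\phi(Q_0[u^{-1}])$, and extend it by zero to $\mathbf{G}(\A)$. Let $\Phi_\phi(s)=\sum_{\gamma\in\mathbf{G}(\Q)}\tilde\phi(\gamma^{-1}s)$. Only finitely many functions $\Phi_\phi$ arise as $Q_0$ varies, and $\int\Phi_\phi=\overline\phi\int\Phi_1$. So for large $\Delta$, (\ref{EMMV}) gives
\begin{equation*}
\int_{[\mathbf{H}]}\Phi_\phi(sx)ds\leqslant(\overline\phi+\eta)\int_{[\mathbf{H}]}\Phi_1(sx)ds\qquad\text{for all }x.
\end{equation*}
Unfold both sides. A coset $\mathbf{H}(\Q)\gamma$ contributes only if $\gamma\in\mathbf{H}(\A_f)\mathbf{G}(\widehat\Z)$, that is, only if $Q=Q_0[\gamma]$ lies in $\mathcal{G}$. Its contribution to the left side is then $\phi(Q)\int_{\mathbf{H}(\R)}\omega(\gamma^{-1}sx)ds$, times the volume of $\mathbf{H}(\A_f)\cap\mathbf{G}(\widehat\Z)$. Multiply by $H(Q_0[x])$, integrate over $x$, and take $\gamma^{-1}sx$ as the new variable. The lemma follows.
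\end{proof}

Equidistribution of genera gives nothing if $f_t$ is concentrated on $r\equiv0\pmod N$. This is the analogue of Kelmer's scarring on isotropic subtori [Ke]. We exclude it by an uncertainty principle. When $g\geqslant2$ the vector $h$ lies in many Lagrangian subspaces, and $f_t$ cannot be concentrated in this way for all of them.

\begin{lemma3c}
Let $n\geqslant4$, and fix $h$, $\Omega$ and $\varepsilon>0$. There are $J$ and $q_0$ with the following property. For each product $N$ of $J$ distinct primes $q>q_0$ there is $\Delta_N$ such that
\begin{equation*}
\int_\Omega\langle\mathcal{C}_hf_t,f_t\rangle d\tau\leqslant\varepsilon A(t)
\end{equation*}
whenever $q\,\|\,t$ for all $q\mid N$, and $p\,\|\,t$ for some prime $p>\Delta_N$. This holds for all $u_q$, all $k$ and all $F\in\M_k$.
\end{lemma3c}
\begin{proof}
Let $\Lambda_0=\{0\}\times\Z^g$, and let $K$ be large. As $g\geqslant2$, we can choose $\gamma_1,\dots,\gamma_K\in\Gamma_g$ with $h_0\gamma_i=h$ such that the Lagrangians $\Lambda_i=\Lambda_0\gamma_i$ are distinct. Take $q_0\geqslant K^2$ so large that they remain distinct modulo every prime $q>q_0$. For such a prime $q\,\|\,t$, consider the orthogonal projections
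\begin{equation*}
E_q^i=q^{-g}\sum_{a\in\Lambda_i/q\Lambda_i}U_q(a).
\end{equation*}
By (\ref{U}), $E_q^iU_q(a)E_q^i$ equals $E_q^i$ if $a\in\Lambda_i$ modulo $q$, and vanishes otherwise. Hence $\|E_q^iE_q^jE_q^i\|\leqslant1/q$ for $i\neq j$. The norm of $\sum_iE_q^i$ equals that of the block matrix $(E^i_qE^j_q)$, so
\begin{equation}
\Big\|\sum_{i\leqslant K}E_q^i\Big\|\leqslant1+Kq^{-1/2}\leqslant2.\label{uncertainty}
\end{equation}
We take $\Delta_N\geqslant q_0$, so this holds for $p$ as well.

Call $r$ \textit{good} if $p\nmid r$, and $q\nmid r$ for more than $J/2$ of the primes $q\mid N$. Let $\phi_1$ be the restriction of $\phi_0$ to good $r$. Then
\begin{equation*}
\phi_0(r)\leqslant\phi_1(r)+1_{p\mid r}+\frac2J\sum_{q\mid N}1_{q\mid r}.
\end{equation*}
Apply this at the point $\gamma_i\tau$. By (\ref{equiv}) and (\ref{Utheta}), $\phi_0$ corresponds to $\mathcal{C}_h$ at $\tau$, and $1_{q\mid r}$ corresponds to $E_q^i$. Averaging over $i$ and using (\ref{uncertainty}), we obtain
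\begin{equation}
\int_\Omega\langle\mathcal{C}_hf_t,f_t\rangle d\tau\leqslant\frac6K\int_\Omega\|f_t\|^2d\tau+\max_i\int_{\gamma_i\Omega}\langle\phi_1f_t,f_t\rangle d\tau.\label{split}
\end{equation}

Write $V=s\,x\,{}^tx$ with $s>0$ and $x\in\SL_g(\R)$. Choose a smooth compactly supported weight $\chi(V)=\omega(x)\omega_1(s)\geqslant0$ so large that the last term of (\ref{split}) is at most $\int\chi(V)P_t(V;\phi_1)dV$. The weight depends on $K$, $h$ and $\Omega$, but not on $J$ or $N$.

In (\ref{parseval}) we have $Q\equiv-r\,{}^tr\pmod{t}$. Thus $\phi_0(r)$ is a function of $Q$ modulo $N$, and goodness depends only on the genus of $Q$. The sum $\sum_{r\,(2t)}|a(t,r,Q)|^2$ is also constant on genera. Indeed, let $Q'=Q[u]$ with $u\in\SL_g(\widehat\Z)$, and let $r'\equiv{}^tur\pmod{2t}$. Then (\ref{square}) and (\ref{genus}) give $a(t,r',Q')=a(t,r,Q)$.

Consider a good genus which occurs in (\ref{parseval}). Its members have rank one modulo $p$, so their primitive multiples have determinant divisible by $p$. If $q\nmid r$, then the mean of $\cos^2(2\pi u_q\,r\cdot m/q)$ over nonzero $m\in\mathbb{F}_q^g$ is $(q^g/2-1)/(q^g-1)\leqslant1/2$. Hence $\overline{\phi_0}\leqslant2^{-J/2}$. For large $\Delta_N$ we may therefore apply Lemma 3b, with $\eta=2^{-J/2}$ and $H(Q)=e^{-\pi s\tr(Q)/t}$, to each good genus and each $s$. This gives
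\begin{equation*}
\int\chi(V)P_t(V;\phi_1)dV\leqslant2^{1-J/2}\int\chi(V)P_t(V;1)dV\ll_\chi2^{-J/2}A(t).
\end{equation*}
Choosing first $K$ and then $J$ large in (\ref{split}) proves the lemma.
\end{proof}

For $n=2$ only one Lagrangian contains $h$. Here we instead remove a large prime from $t$, which lengthens the horocycle over which we integrate. Fix $0<\delta<1$. Let $a^\flat(t,r,D)$ be the sum of the absolute values of the terms with $d>k^\delta$ in (\ref{maass}), where $D=Q=4tm-r^2$. Let $P_t^\flat(V)$ be the right side of (\ref{parseval}) with $\phi=1$ and with $a^\flat$ in place of $a$.

\begin{lemma3d}
Let $n=2$. Suppose that $p\,\|\,t$ for a prime $p>\max(k^\delta,N^2,2R)$. Then
\begin{equation*}
\int_{1/R}^RP_t(V;\phi_0)\frac{dV}{V^2}\ll_R\Big(\frac56\Big)^JB(t)+\int_{1/R}^RP_t^\flat(V)\frac{dV}{V^2}.
\end{equation*}
\end{lemma3d}
\begin{proof}
Put $t_1=t/p$. The terms of (\ref{maass}) with $p\nmid d$ add up to $a(t_1,r,D)$, and the others are bounded by $a^\flat(t,r,D)$. Given $D$ and $r$ modulo $2t_1$, at most two classes $r$ modulo $2t$ satisfy $r^2\equiv-D\pmod{4t}$. So (\ref{parseval}) gives
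\begin{equation*}
P_t(V;\phi_0)\leqslant4p^{k-1}P_{t_1}(V/p;\phi_0)+2P_t^\flat(V).
\end{equation*}
Fold the first term into the standard fundamental domain $\mathcal{F}$. By (\ref{equiv}),
\begin{equation}
\int_{1/R}^RP_{t_1}(V/p;\phi_0)\frac{dV}{V^2}\leqslant\frac1p\int_{\mathcal{F}}\ \sum_{\substack{c\geqslant1,\ d\in\Z\\ |c\tau+d|^2\leqslant pRV}}\langle\mathcal{C}_{(c,d)}f_{t_1},f_{t_1}\rangle\,d\tau,\label{fold}
\end{equation}
where the operators now have index $t_1$. The value $c=0$ is absent because $p>2R$.

Let $q\nmid c$. The mean of $C_q(u_qc,u_qd)^2$ over $d$ modulo $q$ is $\frac12+\frac14(E+E^*)$, where $E$ is the mean of $U_q(2u_qc,b)$ over $b$. Put $s=2u_qct_1/q$, which is nonzero modulo $q$. By (\ref{Utheta}), $E$ maps the span of the $\theta_r$ with $r\equiv-s\pmod q$ isometrically onto the span of those with $r\equiv s$, and it kills the other $\theta_r$. Hence $\|E+E^*\|\leqslant1$, and the mean has norm at most $3/4$.

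In (\ref{fold}) we have $c\leqslant\sqrt{pR/V}$, and $d$ lies in an interval of length $2\sqrt{pRV}\geqslant N$. Cover this interval by complete residue systems modulo $N$. Then the sum of the operators $\mathcal{C}_{(c,d)}$ has norm
\begin{equation*}
\ll\sqrt{pRV}\sum_{c\leqslant\sqrt{pR/V}}\ \prod_{q\mid N,\ q\nmid c}\frac34\ \leqslant\ pR\prod_{q\mid N}\Big(\frac34+\frac1{4q}\Big)\leqslant pR\Big(\frac56\Big)^J.
\end{equation*}
So (\ref{fold}) is $O_R((5/6)^JA(t_1))$. Finally $p^{k-1}A(t_1)\ll p^{k-1}B(t_1)\leqslant B(t)$.
\end{proof}

We can now prove Theorem 2.3. By Lemma 3a, (\ref{density}) and Cauchy's inequality, the following is enough. For each $\varepsilon>0$ we must find a set $\mathcal{T}$ of lower density at least $1-\varepsilon$, and a choice of $N$ for each $t\in\mathcal{T}$, such that
\begin{equation}
\limsup_{k\to\infty}\sum_{t\in\mathcal{T}}I(t)\int_\Omega\langle\mathcal{C}_hf_t,f_t\rangle d\tau\ll\varepsilon.\label{enough}
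\end{equation}

If $n\geqslant4$, take $J$ and $q_0$ from Lemma 3c. Let $\mathcal{T}$ consist of the $t$ which have $J$ primes $q\,\|\,t$ in $(q_0,z]$, and also a prime $p\,\|\,t$ exceeding each of the finitely many corresponding $\Delta_N$. For large $z$ this set has the required density. Lemma 3c and (\ref{density}) give (\ref{enough}).

If $n=2$, we may assume by (\ref{equiv}) that $h=h_0$. After enlarging $R$ we may also assume that $1/R\leqslant V\leqslant R$ on $\Omega$. Choose $J$ with $(5/6)^J<\varepsilon$. Let $\mathcal{T}$ consist of the $t$ which have $J$ primes $q\,\|\,t$ in $(q_0,z]$, where $q_0$ is a large constant, and also a prime $p\,\|\,t$ with $p>t^{2\delta}$. This set has the required density when $z$ is large and $\delta$ is small. The $t\leqslant\sqrt k$ are negligible by (\ref{tail}). Lemma 3d applies to the other $t\in\mathcal{T}$ once $k$ is large, and the terms $P_t^\flat$ contribute $o(1)$ by Lemma 5.2. This gives (\ref{enough}) and proves Theorem 2.3.

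\section{Some bounds involving Hecke eigenvalues}
Let $\lambda_f(m)$ be the Hecke eigenvalues of $f$, normalized so that $|\lambda_f(p)|\leqslant2$ by Deligne's theorem. Put $L_f(s)=\sum\lambda_f(m)m^{-s}$.

\subsection{Norms of the Fourier--Jacobi coefficients}
Put $b(t)=\Gamma(k)(4\pi)^{-k}t^{1-k}A(t)$. Let $E(Z,s)=\sum y(\gamma Z)^s$, summed over $\Gamma_n$ modulo the stabilizer of $y$. This is an Epstein zeta function in $2n$ variables, restricted to primitive vectors. It converges for $s>n$ and has a simple pole with constant residue at $s=n$. Unfolding gives, with a constant $c_n>0$,
\begin{equation}
\int_{\mathcal{A}_n}E(Z,s)|F|^2(\det Y)^kd\mu=c_n\frac{\Gamma(k+s-n)}{(4\pi)^{s-n}\Gamma(k)}\sum_t\frac{b(t)}{t^{s-n+1}}.\label{RS}
\end{equation}
For $\|F\|=1$, the residue of $\sum b(t)t^{-s}$ at $s=1$ is therefore a positive constant depending only on $n$.

Up to a constant factor, $A(t)$ is the squared Petersson norm of the $t$-th Fourier--Jacobi coefficient. When $F$ is the Ikeda lift of $f$, the main theorem of [K-K] states in our normalization that
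\begin{equation}
\sum_t\frac{b(t)}{t^s}=b(1)\,\zeta(s)\,L_f\Big(s+\frac{n-1}2\Big)\frac{\zeta(s+n-1)}{\zeta(2s+2n-2)}.\label{KK}
\end{equation}
The case $n=2$ is due to Kohnen and Skoruppa [K-S].

\begin{lemma4.1}
Every unit vector $F\in\M_k$ satisfies $b(t)\ll\sigma(t)$.
\end{lemma4.1}
\begin{proof}
For an Ikeda lift of norm one, comparing residues gives
\begin{equation}
b(1)=c_n'\,L_f\big((n+1)/2\big)^{-1}\label{b1}
\end{equation}
with $c_n'>0$. This is bounded, by Deligne's theorem. The factor multiplying $b(1)\zeta(s)$ in (\ref{KK}) has coefficients at most $d_3(m)m^{-1/2}$ in modulus. Hence $b(t)\ll\sigma(t)$ for Ikeda lifts. If $F=\sum x_jF_j$ with $F_j$ orthonormal Ikeda lifts, then $b_F(t)=\sum|x_j|^2b_{F_j}(t)$ by Lemma 5.1, and the bound follows in general.
\end{proof}

\subsection{The first coefficients in degree two}
For $n=2$, let $T_p$ be the operator on $\M_k$ which multiplies the lift of $f$ by $\lambda_f(p)$. By [E-Z, \S\S4--6], it sends the normalized coefficients $\tilde c(D)=c(D)D^{3/4-k/2}$ to
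\begin{equation}
\tilde c(p^2D)+\Big(\frac{-D}p\Big)p^{-1/2}\tilde c(D)+\tilde c(D/p^2).\label{hecke}
\end{equation}

\begin{lemma4.2}
Let $n=2$. Every unit vector $F\in\M_k$ satisfies $\sum_{D\leqslant x}\rho_F(D)\ll1+x/k$. Every sequence of normalized Hecke eigenforms in $\M_k$ with $k\to\infty$ is admissible.
\end{lemma4.2}
\begin{proof}
The strip $0\leqslant{\rm Re}\,\tau\leqslant 1$, $V>V_0$ covers $\mathcal{A}_1$ at most $1+10/V_0$ times [Iw, Lemma 2.10]. So (\ref{parseval}) gives
\begin{equation*}
\sum_D|c(D)|^2\int_{V_0}^\infty V^{k-5/2}e^{-\pi DV}dV\ll(1+V_0^{-1})A(1).
\end{equation*}
Take $V_0=k/(10x)$. For $D\leqslant x$ the integral is $\gg\Gamma(k-3/2)(\pi D)^{3/2-k}$. Since $b(1)\ll1$, the first claim follows.

For an eigenform, (\ref{hecke}) at $p^2D$ gives $\tilde c(D)=\lambda_f(p)\tilde c(p^2D)-\tilde c(p^4D)$. Hence $\rho_F(D)\leqslant5(\rho_F(p^2D)+\rho_F(p^4D))$. Summing over $p\leqslant z$, we get $\pi(z)\rho_F(D)\ll1+z^4D/k$. Now let $k\to\infty$, and then $z\to\infty$.
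\end{proof}

\section{Technical Lemmata}
Two statements were used above without proof: the vanishing of the cross terms in Lemma 4.1, and the bound for the terms $P_t^\flat$ in \S3.

\subsection{Different lifts have orthogonal Fourier--Jacobi coefficients}
\begin{lemma5.1}
Let $F$ and $F'$ be the Ikeda lifts in $\M_k$ of different normalized eigenforms $f$ and $f'$. Then $\int_{\mathcal{A}_g}\langle f_t,f_t'\rangle d\tau=0$ for every $t$.
\end{lemma5.1}
\begin{proof}
For $n=2$, the $t$-th coefficient is the image of the first under an operator $V_t$, and $V_t^*V_t$ is a combination of Hecke operators [K-S]. This settles that case.

Let $n\geqslant4$, and suppose that one of the integrals is nonzero. By the polarized form of (\ref{RS}), we have $\int E(Z,s)F\overline{F'}(\det Y)^kd\mu\neq0$ for some large real $s$. Fix a prime $p$. Let $\chi$ be an unramified character of $\Q_p^\times$ with $\chi(p)+\chi(p)^{-1}=\lambda_f(p)$; it is unitary by Deligne's theorem. By (\ref{standard}), the representation of $G=\Sp_{2n}(\Q_p)$ generated by $F$ is the spherical constituent of the representation unitarily induced from $\chi\circ\det$ on the Siegel parabolic. By unitarity it is a direct summand. The same holds for $F'$, with a character $\chi'$. The Eisenstein series comes from a representation induced from a positive character of the stabilizer of a line.

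The integral thus gives a nonzero $G$-invariant functional on the smooth sections of a line bundle over the space of triples $(\Lambda,\Lambda',\Q_pu)$, consisting of two Lagrangians and a line. By the localization principle [B-Z, \S6], a single orbit carries such a functional. By Frobenius reciprocity, the stabilizer of a point of that orbit acts on the fibre by a positive character. Comparing arguments, we get
\begin{equation}
\chi(\det\gamma|_\Lambda)=\chi'(\det\gamma|_{\Lambda'})\label{phase}
\end{equation}
for every $\gamma\in G$ which preserves $\Lambda$ and $\Lambda'$ and fixes $u$.

Split $\Q_p^{2n}=\mathcal{V}_1\perp\mathcal{V}_2$, compatibly with both Lagrangians, so that they coincide in $\mathcal{V}_1$ and are transverse in $\mathcal{V}_2$. We choose dual isotropic subspaces $\mathcal{U}$ and $\mathcal{U}^*$ as follows.
\begin{itemize}
\item If $\dim(\Lambda\cap\Lambda')\geqslant2$, let $\mathcal{U}=\Lambda\cap\Lambda'$. Let $\mathcal{U}^*$ be a Lagrangian complement in $\mathcal{V}_1$, chosen so that the $\mathcal{V}_1$-component of $u$ lies in $\mathcal{U}$ or in $\mathcal{U}^*$.
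\item Otherwise let $\mathcal{U}=\Lambda\cap\mathcal{V}_2$ and $\mathcal{U}^*=\Lambda'\cap\mathcal{V}_2$. These have dimension at least $3$.
\end{itemize}
Let $u_1$ and $u_2$ be the components of $u$ in $\mathcal{U}$ and $\mathcal{U}^*$. In both cases there is $m\in\mathcal{U}$ orthogonal to $u_2$ and outside $\Q_pu_1$. Choose a functional $\beta$ on $\mathcal{U}$ with $\beta(u_1)=0$ and $\beta(m)=p-1$. Let $\gamma$ act by $1+\beta(\cdot)m$ on $\mathcal{U}$, contragrediently on $\mathcal{U}^*$, and trivially on the orthogonal complement of $\mathcal{U}\oplus\mathcal{U}^*$. Then $\gamma$ fixes $u$, and it has determinant $p$ on $\Lambda$ and $p^{\pm1}$ on $\Lambda'$. By (\ref{phase}), $\lambda_f(p)=\lambda_{f'}(p)$. As $p$ was arbitrary, $f=f'$, a contradiction.
\end{proof}

\subsection{Matrices of large content have small contribution}
\begin{lemma5.2}
Let $n=2$ and fix $0<\delta<1$. Along an admissible sequence,
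\begin{equation*}
\sum_tI(t)\int_{1/R}^RP_t^\flat(V)\frac{dV}{V^2}\longrightarrow0 .
\end{equation*}
\end{lemma5.2}
\begin{proof}
Put $\eta=\delta/12$. Index the terms of (\ref{maass}) by the factorizations $T=dT_0$. Let $T_0$ correspond to $(t_0,r_0,D_0)$ and have content $j$. For a given $T$, different $d$ give different $j$. So Cauchy's inequality gives
\begin{equation*}
a^\flat(t,r,D)^2\ll_\eta\sum_{T=dT_0,\ d>k^\delta}j^{1+\eta}d^{2k-2}|c(D_0)|^2.
\end{equation*}
Let $\Theta(u)=\min(u,1/u)^4$. Insert the factors $y^{\pm4}$ and $V^{\pm4}$ and complete both integrals. This shows that
\begin{equation*}
\frac{I(t)}{\sqrt t}\int_{1/R}^RV^{k-5/2}e^{-\pi DV/t}dV\ll_R\frac{\Gamma(k-2)\Gamma(k-3/2)}{(4\pi)^k(\pi D)^{k-3/2}}\,\Theta\Big(\frac tk\Big)\Theta\Big(\frac D{tk}\Big).
\end{equation*}
As $t=dt_0$ and $D=d^2D_0$, the product of the last two factors is at most $\Theta(d\sqrt{D_0}/k)\Theta(t_0/\sqrt{D_0})$. The sum in the lemma is therefore
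\begin{equation*}
\ll\frac1{k^2}\sum_{D_0}\rho_F(D_0)\sum_{d>k^\delta}d\,\Theta\Big(\frac{d\sqrt{D_0}}k\Big)\sum_{t_0}\ \sum_{\substack{r_0\,(2t_0)\\ r_0^2\equiv-D_0\,(4t_0)}}j^{1+\eta}\,\Theta\Big(\frac{t_0}{\sqrt{D_0}}\Big).
\end{equation*}
The congruence $r^2\equiv-D\pmod{4t}$ has $O(t^\eta(t,D)^{1/2})$ solutions, and the sum of this bound over $t\leqslant x$ is $O(x^{1+\eta}D^\eta)$. Apply this to $T_0/j$, for each $j$ with $j^2\mid D_0$. The sum over $t_0$ and $r_0$ is then $O(D_0^{1/2+3\eta})$. The sum over $d$ is $O(k^2D_0^{-1}\min(1,k^{2-2\delta}/D_0))$. We are left with
\begin{equation*}
\sum_D\rho_F(D)\,D^{-1/2+3\eta}\min\big(1,k^{2-2\delta}/D\big).
\end{equation*}
By Lemma 4.2 and a dyadic subdivision, the terms with $D>D_1$ contribute $O(D_1^{-1/4}+k^{-\delta/2})$. For fixed $D_1$ the other terms tend to zero, by admissibility.
\end{proof}

\appendix
\section{The quantum limits in degree two}
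Let $n=2$. We use the classical description of the kernel of the Maass lift, due to Oda [Od]. The series
\begin{equation*}
\mathcal{P}_D(Z)=\sum_{D(\mathbf{x})=D}\mathbf{x}(Z)^{-k}
\end{equation*}
is a nonzero multiple of the lift (\ref{maass}) of the Jacobi Poincar\'e series which represents the functional $c(D)$. Write $G_D=G_{k,D}$. By M\"obius inversion $G_D\in\M_k$, and the $G_D$ with $D\leqslant x$ span the same space as the $\mathcal{P}_D$ with $D\leqslant x$.

We shall use one simple fact repeatedly. Suppose that $|F|^2(\det Y)^kd\mu$ and $|F'|^2(\det Y)^kd\mu$ converge, without loss of mass, to mutually singular measures. Then $\int|FF'|(\det Y)^kd\mu\to0$. This follows from Cauchy's inequality after splitting the space by a continuous cutoff which nearly separates the two limits.

\begin{lemmaA.1}
For fixed $D$ we have $\mu_{G_D}\to\nu_D$ as $k\to\infty$.
\end{lemmaA.1}
\begin{proof}
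By (\ref{cosh}), the function $k^{3/4}(D\det Y)^{k/2}\mathbf{x}(Z)^{-k}$ has modulus $k^{3/4}\cosh^{-k}{\rm dist}(Z,C_{\mathbf{x}})$. The submanifold $C_{\mathbf{x}}$ has real codimension three. So by Laplace's method, the square of this modulus converges to a fixed positive multiple of the volume on $C_{\mathbf{x}}$.

The series converges absolutely and locally uniformly for $k=4$. Hence, on a compact set, all but a fixed finite number of terms make an exponentially small total contribution. Different pairs $\pm\mathbf{x}$ give mutually singular limits, so the cross terms tend to zero. This proves local convergence. The normalization follows from (\ref{tight}).
\end{proof}

The measures $\mu_0$ and $\nu_D$ are mutually singular. In particular $\langle G_D,G_{D'}\rangle\to0$ for $D\neq D'$.

\begin{lemmaA.2}
A sequence of unit vectors $F\in\M_k$ with $\langle F,G_D\rangle\to0$ for every $D$ is admissible.
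\end{lemmaA.2}
\begin{proof}
Let $\mathcal{L}=\prod_p(1-p^{-3/2}T_p+p^{-3})$. The product converges in operator norm, and $\mathcal{L}^{\pm1}$ are bounded, uniformly in $k$. By (\ref{b1}) and Lemma 5.1, the Petersson product of the first Fourier--Jacobi coefficients of $F$ and $F'$ is proportional to $\langle F,\mathcal{L}F'\rangle$. So the functional $c(D)$ on $\M_k$ is proportional to $\langle\,\cdot\,,F_D\rangle$, where $F_D=\mathcal{L}\mathcal{P}_D/\|\mathcal{L}\mathcal{P}_D\|$. By Lemma 4.2,
\begin{equation*}
\rho_F(D)=\rho_{F_D}(D)\,|\langle F,F_D\rangle|^2\ll_D|\langle F,F_D\rangle|^2 .
\end{equation*}
By (\ref{hecke}) and self-adjointness, $T_p\mathcal{P}_D$ lies in the span of the $\mathcal{P}_{D'}$ with $D'\leqslant p^2D$. Truncate the product defining $\mathcal{L}$. This shows that $F_D$ is within $\varepsilon$ of the span of the $G_{D'}$ with $D'\leqslant x$, where $x$ depends only on $D$ and $\varepsilon$. These $G_{D'}$ are asymptotically orthonormal, so $\limsup|\langle F,F_D\rangle|\leqslant\varepsilon$.
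\end{proof}

\begin{proof}[Proof of Theorem 2]
Suppose that $|\langle F,G_D\rangle|^2\to\alpha_D$ for every $D$. Asymptotic orthonormality gives $\sum\alpha_D\leqslant1$. Put
\begin{equation*}
F'=\sum_{D\leqslant x}\langle F,G_D\rangle G_D,\qquad F''=F-F',
\end{equation*}
where $x\to\infty$ sufficiently slowly with $k$. By Lemma A.1, $|F'|^2(\det Y)^kd\mu\to\sum\alpha_D\nu_D$. Moreover $\|F''\|^2\to1-\sum\alpha_D$, and $\langle F'',G_D\rangle\to0$ for every $D$. By Lemmas A.2 and 1.3, $|F''|^2(\det Y)^kd\mu\to(1-\sum\alpha_D)\mu_0$. The cross term tends to zero by singularity. So $\mu_F$ tends to (\ref{limits}).

Every sequence has a subsequence along which all the $|\langle F,G_D\rangle|^2$ converge, and the measure (\ref{limits}) determines the $\alpha_D$. This proves the converse, and shows that there are no other limits.

A sequence of normalized eigenforms $F_0$ has limit $\mu_0$, by Lemmas 4.2 and 1.3. Finally, given any $\alpha_D$ as in (\ref{limits}), the forms
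\begin{equation*}
\sum_{D\leqslant x}\sqrt{\alpha_D}\,G_D+\Big(1-\sum_D\alpha_D\Big)^{1/2}F_0,
\end{equation*}
with $x\to\infty$ slowly, have that limit.
\end{proof}

\section{Zero divisors}
The passage from mass to zeros follows Shiffman and Zelditch [S-Z] and Rudnick [Ru]; see also [J-L-S].

\begin{corollaryB.1}
Let $0\neq F\in\M_k$ with $k\to\infty$. If $n=2$, assume that $\mu_F$ tends to (\ref{limits}) with $\sum\alpha_D<1$. Then, as currents on $\HH_n$,
\begin{equation*}
\frac1k\,[{\rm div}\,F]\longrightarrow-\frac{i}{2\pi}\partial\overline\partial\log\det Y .
\end{equation*}
\end{corollaryB.1}
\begin{proof}
Take $\|F\|=1$. The functions $u_k=k^{-1}\log|F|^2$ are plurisubharmonic. The mean value inequality for $|F|^2$ on small balls gives $\limsup u_k\leqslant-\log\det Y$, locally uniformly. So every subsequence has a further subsequence which tends either to $u\equiv-\infty$, or in $L^1_{\rm loc}$ to a plurisubharmonic function $u\leqslant-\log\det Y$.

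Suppose that $u<-\log\det Y$ at some point. By upper semicontinuity and Hartogs' lemma, a neighbourhood of that point has exponentially small mass. This is impossible, because by Theorems 1 and 2 the limit of $\mu_F$ has full support. Hence $u_k\to-\log\det Y$ in $L^1_{\rm loc}$, and the Poincar\'e--Lelong formula finishes the proof.
\end{proof}

\end{document}
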